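\documentclass[11pt]{amsart}
\usepackage[margin=3.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Random Cayley graphs of groups with few representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

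\begin{abstract}
The Alon--Roichman theorem says that $O(\log|G|)$ random elements of a finite group $G$ give an expander Cayley graph.
We prove that if $G$ has at most $D^K$ irreducible representations of degree at most $D$ for every $D\ge2$, then $K(\log|G|)^\eps$ random elements are enough, for any fixed $\eps>0$.
The factor $K$ is necessary.
In particular, $(\log|G|)^\eps$ random elements suffice in every large group without abelian composition factors.
The proof transfers spectral bounds from representations of small degree to representations of large degree, by way of the tensor square.
\end{abstract}

\maketitle

\section{Introduction}

Every finite group has an expander Cayley graph of logarithmic degree.
Indeed, Alon and Roichman~\cite{AR94} proved that, for each $\lambda>0$, the Cayley graph of $G$ with respect to $O_\lambda(\log|G|)$ random elements is likely to have all of its nontrivial eigenvalues in $[-\lambda,\lambda]$.
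Abelian groups show that the logarithm is needed in general.
Landau--Russell~\cite{LR04} and Loh--Schulman~\cite{LoS04} replaced $|G|$ by the sum of the degrees of the irreducible representations, and Christofides--Markstr\"om~\cite{CM08} sharpened the constant.
That sum is at least $|G|^{1/2}$, so all of these bounds have order $\log|G|$, however far $G$ is from being abelian.

Much more is true when every representation is very large.
Two random elements suffice in $\SL_2(p)$, by Bourgain--Gamburd~\cite{BG08}, and in the simple groups of Lie type of bounded rank, by Breuillard--Green--Guralnick--Tao~\cite{BGGT15}.
Recently Sabatini~\cite{Sab26} showed that boundedly many suffice whenever all nontrivial irreducible representations have degree at least $|G|^c$, for a fixed $c>0$.
These results rest on product theorems in groups of bounded rank.

The classical obstructions to expansion are large abelian sections of small index (Lubotzky--Weiss~\cite{LW93}) and an excess of representations of small degree (de la Harpe--Robertson--Valette~\cite{dHRV93}).
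Sabatini~\cite[Questions~1.1 and 4.4]{Sab25} asked whether boundedly generated groups avoiding both obstructions, and in particular those without abelian composition factors, have bounded expanding generating sets.
For random generators the natural hypothesis is a polynomial bound on $r_D(G)$, the number of irreducible complex representations of degree at most $D$.
For instance, Jezernik~\cite{Jez26} showed that random generating tuples of any fixed length at least $3$ do not expand in a direct power of $A_n$ with superpolynomially many factors.
So we put
\[
    K(G) = \max\Bigl(1,\ \sup_{D\ge2}\frac{\log r_D(G)}{\log D}\Bigr),
\]
and consider the following random counterpart of Sabatini's questions.

\begin{question}\label{ques}
For groups with $K(G)$ bounded, or for groups without abelian composition factors, what is the infimum of the exponents $\alpha$ such that $(\log|G|)^\alpha$ random elements give an expander with high probability?
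\end{question}

The general bounds above give $\alpha\le1$.
We show that the answer is $0$ in both cases, as a consequence of a theorem about arbitrary finite groups.

\begin{theorem}\label{thMain}
Let $\eps,\lambda>0$, and let $G$ be a finite group whose order is sufficiently large in terms of $\eps$ and $\lambda$.
Let $X$ be a tuple of
\[
    k \ge K(G)\,(\log|G|)^{\eps}
\]
independent uniformly random elements of $G$.
Then, with probability at least $1-1/\log|G|$, all nontrivial eigenvalues of $\Cay(G,X)$ lie in $[-\lambda,\lambda]$.
\end{theorem}

\begin{corollary}\label{cor}
The conclusion of Theorem~\ref{thMain} holds, for $|G|$ sufficiently large, in each of the following cases:
\begin{enumerate}[\normalfont(a)]
    \item $G$ has no abelian composition factors, and $k\ge(\log|G|)^\eps$;
    \item $G=\SL_n(\Z/m\Z)$ with $n\ge3$ fixed and $m$ arbitrary, and $k\ge(\log|G|)^\eps$;
    \item every nontrivial irreducible representation of $G$ has degree at least $D\ge2$, and $k\ge(\log|G|)^{1+\eps}/\log D$.
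\end{enumerate}
\end{corollary}

The linear dependence on $K(G)$ is best possible.
To see this, let $p\ge5$ be prime and let $G=(\F_p^2)^r\rtimes\SL_2(p)$.
The nontrivial irreducible representations of $G$ have degree at least $(p-1)/2$, so $K(G)=O(r)$.
A cyclic submodule of $(\F_p^2)^r$ has dimension at most $4$, so $G$ needs at least $r/2$ generators.
Thus Theorem~\ref{thMain} and Corollary~\ref{cor}(c) are sharp up to the factor $(\log|G|)^\eps$.
We do not obtain generating sets of bounded size, and we do not know whether this factor can be replaced by a constant in Theorem~\ref{thMain}.

Here is an outline of the argument.
Let $g_1,g_2,\dots$ be independent uniformly random elements of $G$, and put
\[
    \Sigma_k=\sum_{i=1}^k\frac{g_i+g_i^{-1}}2\in\R[G].
\]
Let $\cE(D,\lambda,k_0)$ be the event that $\|\sigma(\Sigma_k)\|\le\lambda k$ for every $k\ge k_0$ and every nontrivial irreducible representation $\sigma$ of degree at most $D$.
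For $D=\log|G|$ such an event is likely, by matrix concentration.
We then increase $D$ to $|G|$ in about $1/\eps$ steps, each of which is a union bound based on the following estimate.

\begin{theorem}\label{thOne}
Let $q\ge2$ be an integer, let $\eta=1/q$, and let $|G|$ be sufficiently large in terms of $q$.
Put $I=\lceil5\log\log|G|\rceil$ and $T=q^2I$.
Let $D\ge\log|G|$, let $w\ge I^4$ be an integer, and let $k=Tw$.
Then, for every irreducible representation $\rho$ of degree greater than $D$,
\[
    \Pr\Bigl(\cE(D,\eta^4,\eta k)\text{ holds and }\|\rho(\Sigma_k)\|>6\eta k\Bigr)\le D^{-\eta w/10}.
\]
\end{theorem}

Two features of this bound matter: the degree of $\rho$ does not appear, and the base of the exponential is $D$.
For the first, we add the generators in batches of size $w$, and show that the proportion of eigenvalues above a threshold decays doubly exponentially as the threshold rises.
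A batch does its job if most of its members move the current space of large eigenvalues far from itself.
For the second, we observe that the projection onto this space is a vector in $\rho\otimes\bar\rho$.
By the Cauchy--Schwarz inequality, the spectral bound already known controls its components of degree at most $D$, and the remaining components cause trouble only with probability $D^{-1/5}$.

\begin{remark}
The proofs of Theorems~\ref{thMain} and \ref{thOne} use no structure theory and no product theorem.
The classification of finite simple groups enters only in the deduction of Corollary~\ref{cor}(a).
Passing to $\rho\otimes\bar\rho$ in order to exploit a spectral gap is a classical device, used for example in \cite{dHRV93}, and the doubly exponential recursion is analogous to the layered induction of Azar--Broder--Karlin--Upfal~\cite{ABKU99}.
\end{remark}

\section{Preliminaries}

If $X=(g_1,\dots,g_k)$, then $\Cay(G,X)$ is the $2k$-regular multigraph on $G$ with an edge from $x$ to $xg_i$ for each $x\in G$ and each $i$.
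Its \emph{nontrivial eigenvalues} are those of the normalized adjacency operator on the functions of mean zero.
Equivalently, they are the eigenvalues of the matrices $\rho(\Sigma_k)/k$, where $\rho$ ranges over the nontrivial irreducible representations of $G$.

All representations are finite-dimensional and unitary, and logarithms are natural unless a base is shown.
We write $\|A\|$ for the operator norm, $\|A\|_2=(\tr A^*A)^{1/2}$ for the Hilbert--Schmidt norm, and $\Re A=(A+A^*)/2$.
For a Hermitian $d\times d$ matrix $H$ and $x\in\R$, let
\[
    n(H,x)=\frac1d\,\#\{\text{eigenvalues of $H$ greater than $x$}\},
\]
counted with multiplicity.
By the min-max principle, $n(H',x+y)\le n(H,x)$ whenever $\|H'-H\|\le y$.

We need two second moment estimates.
The second is the multiplicity argument of Sarnak--Xue~\cite{SX91} and Gowers~\cite{Gow08}.

\begin{lemma}\label{lemSchur}
Let $g\in G$ be uniformly random.
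\begin{enumerate}
    \item If $\rho$ is irreducible of degree $d$, then $\E|\tr(\rho(g)A)|^2=\|A\|_2^2/d$ for every $d\times d$ matrix $A$.
    \item If every irreducible constituent of $\pi$ has degree at least $D$, then
    $\E|\langle\pi(g)a,b\rangle|^2\le\|a\|^2\|b\|^2/D$ for all vectors $a,b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Schur orthogonality.
For (2), the operator $Q=\E\,\pi(g)aa^*\pi(g)^*$ is positive, commutes with $\pi(G)$, and has trace $\|a\|^2$.
Its eigenspaces are subrepresentations, so $\|Q\|\le\|a\|^2/D$.
The expectation in question is $\langle Qb,b\rangle$.
\end{proof}

Small representations are handled by matrix concentration, as in \cite{LR04,LoS04}.

\begin{lemma}\label{lemHoeffding}
If $\rho$ is nontrivial and irreducible of degree $d$, and $\eta>0$, then
\[
    \Pr\bigl(\|\rho(\Sigma_k)\|\ge\eta k\bigr)\le2d\,e^{-\eta^2k/8}.
\]
\end{lemma}
\begin{proof}
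The matrices $\Re\rho(g_i)$ are independent Hermitian contractions of mean zero, so this is the matrix Hoeffding inequality \cite[Theorem~1.3]{Tro12}.
\end{proof}

\begin{lemma}\label{lemTail}
Let $0\le p\le1$.
Suppose that each of $m$ successive trials fails with probability at most $p$, conditionally on the past.
Then the probability that more than $\eta m$ trials fail is at most $2^mp^{\eta m}$.
\end{lemma}
\begin{proof}
Take a union bound over the possible sets of failing trials.
\end{proof}

\section{Representation growth and expansion}

In this section we deduce Corollary~\ref{cor} from Theorem~\ref{thMain}, and Theorem~\ref{thMain} from Theorem~\ref{thOne}.

\subsection{Representation growth and extensions}

The parameter $K$ grows at most additively along a subnormal series.

\begin{lemma}\label{lemExt}
If $G=G_0\trianglerighteq G_1\trianglerighteq\dots\trianglerighteq G_\ell=1$ with $\ell\ge1$, then
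\[
    K(G)\le5\sum_{i=1}^\ell K(G_{i-1}/G_i).
\]
\end{lemma}
\begin{proof}
Let $N\trianglelefteq G$ and $D\ge2$.
Every irreducible representation of $G$ of degree at most $D$ lies over an irreducible representation $\theta$ of $N$ of degree at most $D$.
Fix $\theta$, and fix one such representation $\rho_0$ of $G$ lying over it.
If $\rho$ is any other, then $\rho\otimes\bar\rho_0$ has nonzero $N$-invariant vectors, so it contains an irreducible representation $\sigma$ of $G/N$ of degree at most $D^2$.
Then $\rho$ is a constituent of $\sigma\otimes\rho_0$, which has degree at most $D^3$.
Therefore
\[
    r_D(G)\le r_D(N)\,D^3\,r_{D^2}(G/N)\le r_D(N)\,D^{5K(G/N)}.
\]
Now iterate along the series.
\end{proof}

\begin{proposition}\label{propAnab}
If $G\ne1$ has no abelian composition factors, then
\[
    K(G)=O\bigl((\log\log|G|)^2\bigr).
\]
\end{proposition}
\begin{proof}
For a finite group $A$ let $\zeta_A(s)=\sum_\chi\chi(1)^{-s}$, the sum being over the irreducible characters.
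Liebeck and Shalev \cite[Theorem~1.1]{LS05} proved that, for $s>1$, $\zeta_S(s)\to1$ as $S$ runs through the nonabelian finite simple groups.
In particular $\zeta_S(2)\le C$ for an absolute constant $C\ge1$, and so $\zeta_S(s)\le1+C2^{2-s}$ for $s\ge2$.
Suppose that $A$ is a direct product of $m$ nonabelian simple groups, and take $s=2+\log_2(Cm)$.
Then $\zeta_A(s)\le(1+1/m)^m<4$, so $r_D(A)\le4D^s$.
Hence
\begin{equation}\label{eqSemisimple}
    K(A)=O(\log 2m).
\end{equation}

Next we recall why the socle series of $G$ is short.
The socle of $G$ is a product $A=S_1\times\dots\times S_m$ of nonabelian simple groups, with $m\le\log|G|$ and $C_G(A)=1$.
Let $N$ be the kernel of the action of $G$ on $\{S_1,\dots,S_m\}$.
Then $N/A$ embeds in $\prod_i\Out(S_i)$, which is solvable by the Schreier conjecture.
Since $G$ has no abelian composition factors, $N=A$, and so $G/A$ is a permutation group of degree $m$.
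If the socle of $G/A$ has $m'$ simple factors, then it contains $C_2^{m'}$, because these factors have even order.
An elementary abelian $2$-group acting faithfully on $m$ points has rank at most $m/2$, so $m'\le m/2$.

Repeating this argument, we find that the socle series of $G$ has length $O(\log\log|G|)$, and that each of its factors is a product of at most $\log|G|$ simple groups.
The result follows from \eqref{eqSemisimple} and Lemma~\ref{lemExt}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In case (a), use Proposition~\ref{propAnab} and apply Theorem~\ref{thMain} with $\eps/2$.
Case (b) is similar: for $n\ge3$ the group $\SL_n(\Z)$ has polynomial representation growth by Lubotzky--Martin~\cite{LM04}, so $K(G)=O_n(1)$.
In case (c) we have $r_E(G)=1$ for $1\le E<D$ and $r_E(G)\le|G|$ for all $E$, so $K(G)\le\log|G|/\log D$.
\end{proof}

\subsection{Reduction to a single representation}

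Assuming Theorem~\ref{thOne}, we prove Theorem~\ref{thMain}.
Write $K=K(G)$.
Throughout, $|G|$ is large in terms of $\eps$ and $\lambda$ only.

Fix an integer $J>1/\eps$, and put
\[
    L=(\log|G|)^{1/J},\qquad D_j=(\log|G|)^{L^j}\quad(0\le j\le J).
\]
Then $D_J\ge|G|$.
Choose an integer $q_J\ge\max(2,7/\lambda)$, let $k_J=K(\log|G|)^\eps$, and for $j=J,\dots,1$ define
\[
    q_{j-1}=7q_j^4,\qquad k_{j-1}=\frac{k_j}{2q_j}.
\]
The integers $q_j$ depend only on $\eps$ and $\lambda$.
Hence there is $c=c(\eps,\lambda)>0$ such that
\begin{equation}\label{eqk}
    k_j\ge cK(\log|G|)^\eps\qquad(0\le j\le J).
\end{equation}
Let $\cE_j=\cE(D_j,7/q_j,k_j)$.
It is enough to show that $\Pr(\cE_J)\ge1-1/\log|G|$.

There are at most $D_0^K$ irreducible representations of degree at most $D_0=\log|G|$.
By Lemma~\ref{lemHoeffding} and \eqref{eqk},
\[
    1-\Pr(\cE_0)\le2D_0^{K+1}\sum_{k\ge k_0}e^{-k/(8q_0^2)}\le e^{-L}.
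\]

Now let $1\le j\le J$.
Put $q=q_j$ and $D=D_{j-1}$, and let $\eta,I,T$ be as in Theorem~\ref{thOne}.
Let $w_0=\lfloor k_j/T\rfloor$.
Since $T=O_{\eps,\lambda}(\log\log|G|)$ and $1/J<\eps$, it follows from \eqref{eqk} that
\[
    w_0\ge I^4,\qquad \eta w_0\ge20KL,\qquad Tw_0\ge k_j/2,\qquad T\le\eta k_j.
\]
For $w\ge w_0$ we have $\eta Tw\ge k_{j-1}$, and also $7/q_{j-1}=\eta^4$.
So $\cE_{j-1}$ implies $\cE(D,\eta^4,\eta Tw)$ for every $w\ge w_0$.

Suppose that $\cE_{j-1}$ holds and $\cE_j$ does not.
Then $\|\rho(\Sigma_k)\|>7\eta k$ for some $k\ge k_j$ and some irreducible $\rho$ with $D<\deg\rho\le D^L$.
With $w=\lfloor k/T\rfloor\ge w_0$, this gives
\[
    \|\rho(\Sigma_{Tw})\|>7\eta k-T\ge6\eta Tw.
\]
There are at most $D^{KL}$ choices for $\rho$, so by Theorem~\ref{thOne}
\[
    \Pr(\cE_{j-1}\setminus\cE_j)
    \le D^{KL}\sum_{w\ge w_0}D^{-\eta w/10}
    \le2D^{-KL}\le2e^{-L}.
\]
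Altogether $\cE_J$ fails with probability at most $(2J+1)e^{-L}\le1/\log|G|$, as required.

\section{Large eigenvalues in an irreducible representation}

It remains to prove Theorem~\ref{thOne}.
Throughout this section $\rho$ is an irreducible representation of $G$ of degree $d$, and $0<\eta<1$.
We start with a weak bound for the proportion of large eigenvalues, which holds with very high probability.

\begin{lemma}\label{lemStart}
With probability at least $1-2^kd^{-\eta k}$, for all $m\le k$ and both signs we have
\[
    n\bigl(\pm\rho(\Sigma_m),2\eta k\bigr)\le\eta^{-2}\bigl(k^{-1}+d^{-1/2}\bigr).
\]
\end{lemma}
\begin{proof}
Define Hermitian matrices $R_0,\dots,R_k$ as follows, starting with $R_0=0$.
If
\[
    |\tr(\rho(g_m)R_{m-1})|\le(m-1)\sqrt d,
\]
put $R_m=R_{m-1}+\Re\rho(g_m)$.
Otherwise put $R_m=R_{m-1}$ and say that $g_m$ is \emph{rejected}.
Since $\|R_{m-1}\|_2^2\le(m-1)^2d$, Lemma~\ref{lemSchur}(1) and Markov's inequality show that $g_m$ is rejected with conditional probability at most $1/d$.
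By Lemma~\ref{lemTail}, with the stated probability there are at most $\eta k$ rejections, and in that case $\|\rho(\Sigma_m)-R_m\|\le\eta k$ for all $m\le k$.

By construction $\|R_m\|_2^2\le\|R_{m-1}\|_2^2+2(m-1)\sqrt d+d$, so $\|R_m\|_2^2\le k^2\sqrt d+kd$.
Therefore
\[
    n\bigl(\pm\rho(\Sigma_m),2\eta k\bigr)\le n(\pm R_m,\eta k)\le\frac{k^2\sqrt d+kd}{\eta^2k^2d}.\qedhere
\]
\end{proof}

The next lemma is the only place where the representations of small degree are used.
Markov's inequality alone would give a failure probability of order $\alpha^{1/2}$, which is useless for our union bound unless $\alpha$ is already tiny.

\begin{lemma}\label{lemMove}
Let $D\ge1$, and let $\nu\in\R[G]$ be a symmetric probability measure such that $\|\sigma(\nu)\|\le\eta^4$ for every nontrivial irreducible $\sigma$ of degree at most $D$.
Let $P$ be the orthogonal projection onto a sum of eigenspaces of $\rho(\nu)$ whose eigenvalues have absolute value at least $\eta$, and let $\alpha=\tr(P)/d$.
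If $g\in G$ is uniformly random, then
\[
    \Pr\Bigl(\|P\rho(g)P\|_2^2>3\eta^{-2}\alpha^{3/2}d\Bigr)\le D^{-1/5}.
\]
\end{lemma}
\begin{proof}
We may assume $\alpha>0$.
Let $\pi\cong\rho\otimes\bar\rho$ be the action of $G$ by conjugation on $d\times d$ matrices, with the Hilbert--Schmidt inner product.
Consider the unit vector $v=P/\sqrt{\alpha d}$ and the function
\[
    \phi(g)=\frac{\|P\rho(g)P\|_2^2}{\alpha d}=\langle\pi(g)v,v\rangle.
\]
We must show that $\phi(g)\le3\eta^{-2}\alpha^{1/2}$ with probability at least $1-D^{-1/5}$.

Write $v=v_0+v_1+v_2$, where $v_0$ is invariant, $v_1$ lies in the sum of the nontrivial constituents of $\pi$ of degree at most $D$, and $v_2$ lies in the sum of those of degree greater than $D$.
By Schur's lemma the invariant matrices are the scalars, so $\E\phi(g)=\|v_0\|_2^2=\alpha$.
If $\alpha\le D^{-2/5}$, then $\Pr(\phi(g)>\alpha^{1/2})\le\alpha^{1/2}\le D^{-1/5}$, and we are done.
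So assume $\alpha>D^{-2/5}$.

Let $t\ge0$ be the least integer with $\eta^{4t}\le\alpha$, so that $\eta^{-2t}\le\eta^{-2}\alpha^{-1/2}$.
The matrix $\rho(\nu)^t$ commutes with $P$, and its eigenvalues on the range of $P$ have absolute value at least $\eta^t$.
Hence, for every $g\in G$,
\[
    \eta^t\|P\rho(g)P\|_2
    \le\|P\rho(g)\rho(\nu)^tP\|_2
    \le\sum_{x\in G}\nu^{*t}(x)\|P\rho(gx)P\|_2.
\]
Squaring and using the Cauchy--Schwarz inequality gives
\[
    \eta^{2t}\phi(g)\le\sum_{x\in G}\nu^{*t}(x)\phi(gx)=\langle\pi(g)\pi(\nu)^tv,v\rangle.
\]
The contribution of $v_0$ to the right-hand side is $\alpha$.
By the hypothesis on $\nu$, the contribution of $v_1$ has absolute value at most $\eta^{4t}\le\alpha$.
Thus
\[
    \phi(g)\le\eta^{-2}\alpha^{-1/2}\bigl(2\alpha+|\psi(g)|\bigr),
    \qquad\text{where }\psi(g)=\langle\pi(g)\pi(\nu)^tv_2,v_2\rangle.
\]
Finally $\E|\psi(g)|^2\le1/D$ by Lemma~\ref{lemSchur}(2), so
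\[
    \Pr(|\psi(g)|>\alpha)\le\frac1{D\alpha^2}\le D^{-1/5}.\qedhere
\]
\end{proof}

To make use of this we need a perturbation bound in which only the compression of the perturbation to the top of the spectrum is assumed to be small.

\begin{lemma}\label{lemPerturb}
Let $H$ and $B$ be Hermitian $d\times d$ matrices with $\|B\|\le w$, where $w>0$, and let $x\in\R$.
Let $P$ be the spectral projection of $H$ for the interval $(x-w/\eta,\infty)$.
Then
\[
    n(H+B,x+2\eta w)\le n(H,x)+\frac{\|PBP\|_2^2}{\eta^2w^2d}.
\]
\end{lemma}
\begin{proof}
Let $W$ be spanned by the eigenvectors of $H$ with eigenvalue greater than $x$ and the eigenvectors of $PBP$ with eigenvalue greater than $\eta w$.
Then $\dim W/d$ is at most the right-hand side above.
Let $\xi\perp W$ be a unit vector, and let $b=\|(1-P)\xi\|$.
Then $\langle H\xi,\xi\rangle\le x-wb^2/\eta$, while
\[
    \langle B\xi,\xi\rangle
    =\langle PBP\xi,\xi\rangle+\langle B(1-P)\xi,\xi\rangle+\langle BP\xi,(1-P)\xi\rangle
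    \le\eta w+2wb.
\]
Since $2b-b^2/\eta\le\eta$, we get $\langle(H+B)\xi,\xi\rangle\le x+2\eta w$.
The min-max principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thOne}]
Recall that $\eta=1/q$, $T=q^2I$, $k=Tw$, and $d>D$.
Let $s_0=qI$, so that $s_0w=\eta k$.
For each choice of sign, and for $s_0\le s\le T$ and $0\le i\le I$, define
\[
    H_s=\pm\rho(\Sigma_{sw}),\qquad
    x_{s,i}=2\eta k+3\eta ws+qwi,\qquad
    \alpha_{s,i}=n(H_s,x_{s,i}).
\]
Let $P_{s,i}$ be the spectral projection of $H_s$ for $(x_{s,i},\infty)$, and let $\nu_s=\Sigma_{sw}/(sw)$.
These objects depend only on $g_1,\dots,g_{sw}$.
Since $x_{s,i}\ge\eta k\ge\eta sw$, the eigenvalues of $\rho(\nu_s)$ on the range of $P_{s,i}$ have absolute value at least $\eta$.

For $s<T$ and $i<I$, say that $(s,i)$ is \emph{bad} if $\nu_s$ satisfies the hypothesis of Lemma~\ref{lemMove} and yet more than $\eta w$ of the elements $g=g_{sw+1},\dots,g_{(s+1)w}$ violate
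\begin{equation}\label{eqGood}
    \|P_{s,i}\rho(g)P_{s,i}\|_2^2\le3q^2\alpha_{s,i}^{3/2}d.
\end{equation}
Conditioning on $g_1,\dots,g_{sw}$ and applying Lemmas~\ref{lemMove} and \ref{lemTail}, we see that $(s,i)$ is bad with probability at most $(2D^{-\eta/5})^w$.
As $|G|$ is large, we have $D^{\eta/10}\ge4$ and $2^w\ge2TI+1$.
So the probability that some pair is bad for some sign, or that the conclusion of Lemma~\ref{lemStart} fails, is at most
\[
    2TI\,(2D^{-\eta/5})^w+(2D^{-\eta})^k\le(2TI+1)(2D^{-\eta/5})^w\le D^{-\eta w/10}.
\]
Assume that none of this happens and that $\cE(D,\eta^4,\eta k)$ holds.
We show that $\|\rho(\Sigma_k)\|\le6\eta k$.

Fix the sign, and let $s_0\le s<T$ and $0\le i<I$.
Since $sw\ge\eta k$, the measure $\nu_s$ satisfies the hypothesis of Lemma~\ref{lemMove}.
Let $B$ be the sum of $\pm\Re\rho(g_m)$ over those $m$ with $sw<m\le(s+1)w$ for which $g_m$ satisfies \eqref{eqGood}.
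As $(s,i)$ is not bad, the triangle inequality gives
\[
    \|B\|\le w,\qquad
    \|H_{s+1}-H_s-B\|\le\eta w,\qquad
    \|P_{s,i}BP_{s,i}\|_2^2\le3q^2w^2\alpha_{s,i}^{3/2}d.
\]
We have $x_{s,i+1}-w/\eta=x_{s,i}$ and $x_{s,i+1}+3\eta w=x_{s+1,i+1}$.
So Lemma~\ref{lemPerturb}, with $H=H_s$ and $x=x_{s,i+1}$, yields
\begin{equation}\label{eqRec}
    \alpha_{s+1,i+1}\le n(H_s+B,\,x_{s,i+1}+2\eta w)\le\alpha_{s,i+1}+3q^4\alpha_{s,i}^{3/2}.
\end{equation}

Let $\beta_i=\max_{s_0\le s\le T}\alpha_{s,i}$ and $M=3q^4T=3q^6I$.
Since $\|H_{s_0}\|\le\eta k$, we have $\alpha_{s_0,i}=0$ for all $i$.
Summing \eqref{eqRec} over $s$ therefore gives
\[
    \beta_{i+1}\le M\beta_i^{3/2}\qquad(0\le i<I).
\]
By Lemma~\ref{lemStart}, and because $|G|$ is large in terms of $q$,
\[
    \beta_0\le q^2\bigl(k^{-1}+d^{-1/2}\bigr)\le I^{-5}+q^2(\log|G|)^{-1/2}\le M^{-4}.
\]
By induction $\beta_{i+1}\le\beta_i^{5/4}\le M^{-4}$ for all $i<I$.
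Since $5\log(5/4)>1$, it follows that
\[
    \beta_I\le\exp\bigl(-(5/4)^I\bigr)<1/|G|\le1/d.
\]
But $d\beta_I$ is a nonnegative integer, so $\beta_I=0$.
Hence $H_T=\pm\rho(\Sigma_k)$ has no eigenvalue greater than $x_{T,I}=6\eta k$.
This holds for both signs, and the theorem follows.
\end{proof}

\end{document}
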